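\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\tr{\operatorname{tr}}
\def\mm{\mathfrak{m}}
\def\eps{\varepsilon}

\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{lem}[thm]{\textsc{Lemma}}
\newtheorem{pro}[thm]{\textsc{Proposition}}
\newtheorem{definition}[thm]{\textsc{Definition}}

\title[Classical solutions with nowhere H\"older Hessian]{Classical Solutions of Uniformly Elliptic Equations with Nowhere H\"older Continuous Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{$2020$ {\it Mathematics Subject Classification.\/} Primary 35J60, Secondary 35B65, 28A78.}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction.}

This paper is about the regularity of classical, that is $C^2$, solutions of the fully nonlinear equation
\begin{equation}\label{Eq}
F(D^2u)=0 \quad\quad\textrm{ in }\R^n.
\end{equation}
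The only assumption on $F$ is uniform ellipticity: for some $\Lambda\ge 1$,
\begin{equation}\label{Ell}
\tr N\le F(M+N)-F(M)\le \Lambda \tr N
\end{equation}
for all symmetric matrices $M$ and $N\ge 0$.

Nirenberg \cite{Ni} proved that solutions in the plane are $C^{2,\alpha}$ for some $\alpha>0$. Evans \cite{Ev} and Krylov \cite{Kr} proved the same in all dimensions when $F$ is convex or concave. If $F\in C^1$ then every classical solution is $C^{2,\alpha}$ for all $\alpha<1$, because its difference quotients solve linear equations with equicontinuous coefficients (see \cite{CC} for the general theory). This leaves the question of whether (\ref{Ell}) alone is enough for the step from $C^2$ to $C^{2,\alpha}$, at least on some open set.

We measure the failure of that step as follows. A {\sl modulus} is a non-decreasing function $\omega:(0,1]\to(0,\infty)$ with $\omega(0+)=0$.

\begin{definition}\label{Sdef}
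Let $u\in C^2(\R^n)$, let $T_xu$ be its second order Taylor polynomial at $x$ and let $\omega$ be a modulus. We set
$$
S_\omega(u)=\left\{x\in\R^n;\; \limsup_{y\to x}\frac{|u(y)-T_xu(y)|}{|y-x|^2\,\omega(|y-x|)}=\infty\right\},
$$
and we write $S_\alpha(u)$ when $\omega(r)=r^\alpha$.
\end{definition}

If $x\in S_\omega(u)$ then no multiple of $\omega$ is a modulus of continuity for $D^2u$ at $x$.

The known irregular solutions of (\ref{Eq}) are not classical. Nadirashvili and Vl\u{a}du\c{t} \cite{NV1} found a viscosity solution that is not $C^2$ in dimension twelve. The dimension was lowered to five in \cite{NTV} and \cite{NV2}, and recently to four by Kim \cite{Kim}. In the other direction, Sobral and Teixeira \cite{ST} showed that if {\sl all} solutions of {\sl all} equations with given dimension and ellipticity constants are $C^2$, then they satisfy a uniform $C^{2,\alpha}$ estimate.

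When $DF$ is uniformly continuous, Armstrong, Silvestre and Smart \cite{ASS} proved that viscosity solutions are $C^{2,\alpha}$, for every $\alpha<1$, outside a closed set of Hausdorff dimension at most $n-\eps$. Here $\eps=\eps(n,\Lambda)>0$. What survives for non-differentiable $F$ was asked in \cite[Section 4.5]{FR}. Guti\'errez and Huang \cite{GH} obtain $C^{2,\alpha}$ regularity on an open set of full measure for operators that have convex or concave tangent operators. The work closest to ours is that of Chu \cite{Chu}. For $n\ge5$, Chu constructs $C^{1,1}$ solutions, not $C^2$ but smooth on a dense open set, whose singular set has positive measure. Chu also proves that every solution of (\ref{Eq}) has a pointwise $C^{2,\alpha}$ expansion outside a set of dimension at most $n-\eps(1-\alpha)$. In particular
\begin{equation}\label{ChuBound}
\dim_{\mathcal H}S_\alpha(u)\le n-\eps(1-\alpha),\qquad 0<\alpha<1.
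\end{equation}
It is asked in \cite[Section 1.2]{Chu} whether the factor $1-\alpha$ can be removed, and what the optimal dependence on $\alpha$ is.

We prove the following.

\begin{thm}\label{Main}
For every $n\ge 4$ there is a constant $\Lambda=\Lambda(n)$ with the following property. Given any modulus $\omega$ there exist an operator $F$ satisfying (\ref{Ell}) and a solution $u\in C^2(\R^n)$ of (\ref{Eq}) such that $S_\omega(u)\neq\emptyset$.

If $n\ge 5$ then $F$ and $u$ can be chosen so that $S_\omega(u)$ contains a dense $G_\delta$ subset of $\R^n$ and, in addition,
\begin{equation}\label{Dim}
\dim_{\mathcal H}\big(S_\alpha(u)\cap B\big)\ge n-5(1-\alpha)
\end{equation}
for every $\alpha\in(0,1)$ and every ball $B\subset\R^n$.
\end{thm}

The choice $\omega(r)=1/\ln(2/r)$ gives, for each $n\ge4$, a classical solution that is not $C^{2,\alpha}$ for any $\alpha>0$. For $n\ge5$ its Hessian is not H\"older continuous on any open set. So there is no partial $C^{2,\alpha}$ regularity theorem under (\ref{Ell}) alone, even for solutions already known to be $C^2$. Furthermore, by (\ref{ChuBound}) and (\ref{Dim}) the co-dimension of $S_\alpha(u)$ lies between $\eps(1-\alpha)$ and $5(1-\alpha)$, for one fixed $u$ and all $\alpha$. Hence the factor $1-\alpha$ in Chu's estimate cannot be removed, and its order is optimal.

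We do not treat $n=3$, and for $n=4$ we produce only one irregular point. The case $n=4$ is a short argument based on an estimate from \cite{Kim}. Most of the paper is devoted to $n\ge 5$.

The proof prescribes how the leading harmonic polynomial of $u$ changes with the scale. In $\R^5$ we use functions of the form
$$
U(x)=a(\ln|x|)\,\frac{P(x)}{|x|},
$$
where $P$ is Cartan's harmonic cubic. Near the sphere $|x|=e^t$ the function $U$ is almost homogeneous of degree $2+\kappa(t)$, where $\kappa=a'/a$, and its Hessian has size $a(t)$. We show that $U$ solves an equation with fixed ellipticity as long as $0<\kappa\le1$ and $\ln\kappa$ varies slowly. This allows the degree to pass from three to almost two and back to three, over arbitrarily many scales, while $a$ changes by a bounded factor. Small copies of the resulting smooth profile are then inserted at the points of finer and finer lattices.

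\section{List of notation:}
\begin{enumerate}
\item $\lambda_1(M)\ge\dots\ge\lambda_n(M)$ are the eigenvalues of a symmetric matrix $M$, $\|M\|$ is its operator norm and $M[v,v]=v\cdot Mv$.

\item $c$ and $C$ are positive constants that may change from line to line. They are absolute unless we say otherwise.

\item $S_\omega(u)$ and $S_\alpha(u)$ are the sets in Definition \ref{Sdef}.

\item $E(u,r,x)$ is the distance to quadratic polynomials, see Definition \ref{Edef}.

\item $P$ is the cubic (\ref{Pdef}) and $G_\delta(x)$ is the matrix (\ref{Gdef}).

\item $\theta$, $m(M)$ and $\mm(u)$ are introduced in Definition \ref{margin}.

\item $\mathcal A$ is the class of functions introduced at the start of Section \ref{SecMain}.
\end{enumerate}

\section{Background Material and Plan of the Construction.}

As in \cite{NV1}, we construct the function first and the equation afterwards. The explicit operator in the next lemma is of the form used in \cite{Chu}.

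\begin{lem}\label{operator}
Let $u\in C^2(\R^n)$ and $\theta>0$, and assume that
\begin{equation}\label{pair}
\lambda_1\big(D^2u(x)-D^2u(y)\big)\ge\theta\,\|D^2u(x)-D^2u(y)\|\quad\textrm{ for all }x,y\in\R^n.
\end{equation}
Then $u$ solves (\ref{Eq}) for some $F$ that satisfies (\ref{Ell}) with $\Lambda=1+n/\theta$.
\end{lem}

{\sl Proof:} The function $\mathcal P(M)=\tr M+(n/\theta)\lambda_1(M)$ is subadditive and satisfies (\ref{Ell}) with this $\Lambda$. By (\ref{pair}) it is non-negative on differences of Hessians of $u$. Put
$$
F(M)=\inf_{y\in\R^n}\mathcal P\big(M-D^2u(y)\big).
$$
Subadditivity gives $F(M)\ge-\mathcal P(D^2u(0)-M)$, so $F$ is finite, and it inherits (\ref{Ell}) from $\mathcal P$. For $M=D^2u(x)$ all terms in the infimum are non-negative and the term $y=x$ vanishes. \qed

We will detect points of $S_\omega(u)$ by a quantity that is stable under $C^2$ limits.

\begin{definition}\label{Edef}
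For a continuous function $u$ we let
$$
E(u,r,x)=\frac1{r^2}\inf_{q}\sup_{B_r(x)}|u-q|,
$$
where the infimum is taken over all polynomials of degree at most two.
\end{definition}

This is a seminorm in $u$. Taylor's formula and the inclusion of balls give
\begin{equation}\label{E1}
E(u,r,x)\le\frac12\sup_{B_r(x)}\|D^2u\|,\qquad E(u,r,x)\le Cr\sup_{B_r(x)}|D^3u|
\end{equation}
and
\begin{equation}\label{E2}
E(u,2r,x)\ge\frac14E(u,r,z)\quad\textrm{ if }|x-z|\le r.
\end{equation}
If $v(x)=s^3V((x-z)/s)$ then $E(v,r,z)=sE(V,r/s,0)$. Since a modulus is non-decreasing, we have for $u\in C^2$ that
\begin{equation}\label{E3}
\limsup_{r\to0}\frac{E(u,r,x)}{\omega(r)}=\infty\quad\textrm{ implies }\quad x\in S_\omega(u).
\end{equation}

One identity will be used twice. If $\Psi$ is smooth away from the origin and homogeneous of degree two, and $x=e^t\xi$ with $|\xi|=1$, then
\begin{equation}\label{Leibniz}
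D^2\big(a(\ln|x|)\Psi(x)\big)=a(t)D^2\Psi(\xi)+a'(t)N_\Psi(\xi)+a''(t)\Psi(\xi)\,\xi\otimes\xi,
\end{equation}
where $N_\Psi(\xi)=\xi\otimes\nabla\Psi+\nabla\Psi\otimes\xi+\Psi\,(I-2\xi\otimes\xi)$.

We quote two results. The first is the mass transference principle of Beresnevich and Velani (Theorem 2 in \cite{BV}). It is needed only for (\ref{Dim}).

\begin{thm}\label{MTP}
Let $0<s<d$ and let $\overline B_{r_i}(z_i)$ be a sequence of balls in $\R^d$ with $r_i\to0$. Assume that almost every point of $\R^d$ lies in infinitely many of the balls with centre $z_i$ and radius $r_i^{s/d}$. Then the set of points that lie in infinitely many $\overline B_{r_i}(z_i)$ has infinite $s$-dimensional Hausdorff measure in every ball.
\end{thm}

The second is Proposition 3.1 in \cite{Kim}, with the small parameter of that paper fixed and the function divided by it. It is needed only for $n=4$.

\begin{thm}\label{KimThm}
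Let $q(x)=2(x_1x_4-x_2x_3)$. There is an even function $\Phi\in C^\infty(\R^4\setminus\{0\})$, homogeneous of degree two, such that $H=D^2(\Phi+q\ln|x|)$ satisfies
$$
\max\big\{(H(\xi)-H(\zeta))[v,v];\;|v|=1,\ q(v)=0\big\}\ge c\min(|\xi-\zeta|,|\xi+\zeta|)
$$
for all unit vectors $\xi$ and $\zeta$.
\end{thm}

The plan in $\R^5$ is to keep (\ref{pair}), with one fixed $\theta$, through infinitely many modifications of $P$. At each finite stage the function is smooth and (\ref{pair}) holds with a surplus that is proportional to $|x-y|$. The next modification is paid for from this surplus, so $\theta$ never has to be decreased. Section \ref{SecEst} provides the profile, and Section \ref{SecMain} shows how to insert it.

\section{Estimates of the Hessians.}\label{SecEst}

We identify $\R^5$ with the trace free symmetric $3\times3$ matrices, with $|x|^2=\tr(x^2)$. Cartan's cubic is
\begin{equation}\label{Pdef}
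P(x)=\sqrt6\,\tr(x^3).
\end{equation}
For $0\le\delta\le1$ and $r=|x|$ we let
\begin{equation}\label{Gdef}
\begin{split}
G_\delta(x)&=r^{\delta}D^2\big(r^{-\delta}P\big)\\
&=D^2P-\frac{\delta}{r^2}\big(x\otimes\nabla P+\nabla P\otimes x+PI\big)+\frac{\delta(\delta+2)}{r^4}P\,x\otimes x,
\end{split}
\end{equation}
and $G_\delta(0)=0$. This map is homogeneous of degree one and smooth away from the origin. It is therefore Lipschitz, uniformly in $\delta$.

We begin with its eigenvalues. Both $P$ and $|x|$ are invariant under orthogonal conjugation, so we may assume that
$$
x=\sqrt{2/3}\;r\operatorname{diag}(\cos\phi_1,\cos\phi_2,\cos\phi_3),\qquad\phi_j=\phi+2\pi j/3.
$$
Here $(r,\phi)$ are polar coordinates in the plane of diagonal matrices. On that plane $P=r^3\cos3\phi$, and $\nabla P$ is diagonal. We have $D^2P(x)[v,v]=6\sqrt6\tr(xv^2)$. Hence the three standard off-diagonal matrices are eigenvectors of $D^2P(x)$, with eigenvalues $-6r\cos\phi_j$. On the diagonal plane the eigenvalues are $\pm6r$. It follows that, in all of $\R^5$,
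\begin{equation}\label{Pid}
\Delta P=0,\quad|P|\le r^3,\quad|\nabla P|^2=9r^4,\quad\|D^2P\|=6r,\quad\tr\big((D^2P)^2\big)=126r^2.
\end{equation}

Write $h=\cos3\phi$. By (\ref{Gdef}), the eigenvalues of $G_\delta(x)$ are the three numbers $-r(6\cos\phi_j+\delta h)$ together with the two eigenvalues of
\begin{equation}\label{block}
r\left[\begin{array}{cc}
(6-5\delta+\delta^2)h&-(6-3\delta)\sin3\phi\\
-(6-3\delta)\sin3\phi&-(6+\delta)h
\end{array}\right].
\end{equation}
The middle one of the three numbers $\cos\phi_j$ can be written as $-p/2$ with $p\in[-1,1]$, and then
$$
h=h(p)=\frac{p(3-p^2)}2.
$$
We introduce the functions
$$
f(p)=3p-\delta h,\qquad g(p)=3p+\delta(8-\delta)h,\qquad w=w_1+w_2,
$$
where
$$
w_1(p)=3\sqrt3\sqrt{4-p^2},\qquad w_2(p)=\sqrt{A_1^2h^2+A_0^2(1-h^2)},
$$
$A_1=12-4\delta+\delta^2$ and $A_0=12-6\delta$.

Comparing ordered eigenvalues is the method of \cite{NTV} and \cite{NV2}, which treat $P/|x|^\delta$ for $1\le\delta<2$. The three combinations in the next lemma were used in \cite{Chu} for the function $P+P/|x|$.

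\begin{lem}\label{spectrum}
Let $\lambda_i=\lambda_i(G_\delta(x))$ and put
$$
\sigma=\lambda_1+\lambda_2+\lambda_4+\lambda_5,\qquad d=\lambda_1+\lambda_2-\lambda_4-\lambda_5.
$$
Then $\lambda_3=rf(p)$, $\sigma=-rg(p)$ and $d=rw(p)$.
\end{lem}

{\sl Proof:} The middle one of the numbers $-r(6\cos\phi_j+\delta h)$ is $rf$, and the other two differ by $rw_1$. The eigenvalues of (\ref{block}) differ by $rw_2$. If we subtract $rfI$ from (\ref{block}), the diagonal entries become
$$
r\big((6-4\delta+\delta^2)h-3p\big)\quad\textrm{ and }\quad-r(6h+3p).
$$
Their product is non-positive, because $6-4\delta+\delta^2\ge3$, $h$ has the sign of $p$ and $|h|\ge|p|$. The determinant is then non-positive, so $rf$ lies between the eigenvalues of (\ref{block}). This gives $\lambda_3=rf$ and $d=rw$. Finally $\tr G_\delta(x)=-\delta(9-\delta)rh$, which gives $\sigma=-rg$. \qed

\begin{lem}\label{Psi}
The map $(r,p)\mapsto(rf(p),rw(p))$ is a diffeomorphism from $(0,\infty)\times[-1,1]$ onto a convex subset of $\R^2$. The function $\Gamma$ defined on this set by $\Gamma(rf,rw)=rg$ satisfies, uniformly in $\delta\in[0,1]$,
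$$
c\le\partial_1\Gamma\le C,\qquad|\partial_2\Gamma|\le\frac{24}{35}.
$$
\end{lem}

{\sl Proof:} We estimate $J=f'w-fw'$, $f'g-fg'$ and $g'w-gw'$. Since $f$ and $g$ are odd and $w$ is even, we may take $0\le p\le1$. Then $h'\ge0$ and $h-ph'=p^3\ge0$.

We have $w_1\ge9$ and $w_1'\le0$. Also $6\le A_0\le w_2\le A_1\le\frac32A_0$ and $w_2'\ge0$. Therefore
\begin{equation}\label{w2}
hw_2'=h'w_2\left(1-\frac{A_0^2}{w_2^2}\right)\le\frac59h'w_2,\quad\textrm{ and so }\quad pw_2'\le\frac59w_2.
\end{equation}
Next, $0\le f\le pf'$ and $f'\ge\frac32(1+p^2)$. With (\ref{w2}) this gives
$$
J\ge f'(w-pw_2')\ge f'\left(w_1+\frac49w_2\right)\ge\frac{35}2(1+p^2)\ge35p^3.
$$
In particular $(f/w)'=J/w^2>0$ on $[-1,1]$. So the map is a diffeomorphism onto the convex sector $\{(y_1,y_2);\;y_2>0,\ |y_1|\le y_2f(1)/w(1)\}$.

Differentiating $\Gamma(rf,rw)=rg$ with respect to $r$ and $p$, we find
$$
\partial_1\Gamma=\frac{g'w-gw'}J,\qquad\partial_2\Gamma=\frac{f'g-fg'}J=\frac{3\delta(9-\delta)p^3}J.
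$$
As $3\delta(9-\delta)\le24$, the bound on $\partial_2\Gamma$ follows. By (\ref{w2}),
$$
g'w-gw'=3(w-pw')+\delta(8-\delta)(h'w-hw')\ge\frac43w>0.
$$
Thus $\partial_1\Gamma$ is a positive continuous function of $(p,\delta)\in[-1,1]\times[0,1]$, which gives the remaining bounds. \qed

\begin{pro}\label{cone}
There are constants $c_0,C_0>0$ such that, for all $\delta\in[0,1]$ and $x,y\in\R^5$,
$$
c_0|x-y|\le\lambda_1\big(G_\delta(x)-G_\delta(y)\big)\le\|G_\delta(x)-G_\delta(y)\|\le C_0|x-y|.
$$
\end{pro}

{\sl Proof:} Only the first inequality needs a proof, and by continuity we may assume that $x,y\ne0$. We write $G=G_\delta$.

{\bf Claim:} {\sl $\|G(x)-G(y)\|\ge c|x-y|$.}

{\sl Proof of the claim:} Define a linear map $L$ from symmetric matrices to $\R^5$ by $L(M)\cdot v=\tr(MD^2P(v))$. By (\ref{Pid}) we have $L(I)=0$, $L(D^2P(x))=126x$ and $D^2P\,\nabla P=18r^2x$. Since $D^3P$ is a symmetric tensor, it follows that $L(x\otimes\nabla P+\nabla P\otimes x)=36r^2x$ and $L(x\otimes x)=2\nabla P$. Hence
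$$
L(G(x))=(126-36\delta)x+2\delta(\delta+2)K(x),\qquad K=r^{-4}P\,\nabla P.
$$
The field $K$ is homogeneous of degree one. For unit vectors $x$ and $v$,
$$
v\cdot DK(x)v=(\nabla P\cdot v)^2-4P\,(x\cdot v)(\nabla P\cdot v)+P\,D^2P[v,v]\ge-4-6.
$$
Integrating along the segment from $y$ to $x$ we obtain
$$
L\big(G(x)-G(y)\big)\cdot(x-y)\ge(90-60)|x-y|^2,
$$
and the claim follows.

Now let $\eps=\max(\lambda_1(G(x)-G(y)),0)$, so that $G(x)\le G(y)+\eps I$. We write $[\,\cdot\,]$ for the value of a quantity at $y$ minus its value at $x$. The min-max principle gives $[\lambda_i]\ge-\eps$ for every $i$. Since $\sigma+d=2(\lambda_1+\lambda_2)$ and $\sigma-d=2(\lambda_4+\lambda_5)$, we get
\begin{equation}\label{dsigma}
|[d]|\le[\sigma]+4\eps.
\end{equation}
By Lemma \ref{spectrum}, $-\sigma=\Gamma(\lambda_3,d)$. By Lemma \ref{Psi} and the mean value theorem,
\begin{equation}\label{mvt}
-[\sigma]=\gamma_1[\lambda_3]+\gamma_2[d]\quad\textrm{ with }c\le\gamma_1\le C\textrm{ and }|\gamma_2|\le\frac{24}{35}.
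\end{equation}
Consequently $[\sigma]\le C\eps+\frac{24}{35}([\sigma]+4\eps)$, so $[\sigma]\le C\eps$. Now (\ref{dsigma}) gives $|[\sigma]|+|[d]|\le C\eps$, and then (\ref{mvt}) gives $|[\lambda_3]|\le C\eps$.

The non-negative matrix $G(y)-G(x)+\eps I$ thus has trace $[\sigma]+[\lambda_3]+5\eps\le C\eps$. It follows that $\|G(x)-G(y)\|\le C\eps$, and the claim yields $\eps\ge c|x-y|$. \qed

\begin{definition}\label{margin}
We fix $\theta=c_0/(2C_0)$ and put $m(M)=\lambda_1(M)-\theta\|M\|$. The margin of a function $u\in C^2(\R^5)$ is
$$
\mm(u)=\inf_{x\ne y}\frac{m\big(D^2u(x)-D^2u(y)\big)}{|x-y|}.
$$
\end{definition}

Condition (\ref{pair}) says that $\mm(u)\ge0$. The margin does not change if $u$ is replaced by $s^3u((x-z)/s)$ with $s>0$. The function $m$ is positively homogeneous of degree one, and
\begin{equation}\label{mLip}
|m(M)-m(N)|\le2\|M-N\|.
\end{equation}
By Proposition \ref{cone},
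\begin{equation}\label{mG}
m\big(G_\delta(x)-G_\delta(y)\big)\ge\frac{c_0}2|x-y|.
\end{equation}

We can now construct the profile. It is essential that the constants do not depend on $\rho$.

\begin{pro}\label{profile}
For every $\rho\in(0,1)$ there is a function $U_\rho\in C^\infty(\R^5)$, equal to $P$ outside $B_1$, such that
$$
\mm(U_\rho)\ge c,\qquad\sup_{B_1}\|D^2U_\rho\|\le C,\qquad E(U_\rho,r,0)\ge c\quad\textrm{for }\rho\le r\le1.
$$
\end{pro}

{\sl Proof:} Let $\eta\in(0,1)$ be an absolute constant, to be chosen below. Choose $T>0$ with $e^{-2T-2}\le\rho$. Let $\psi$ be the convolution of the function
$$
t\mapsto\nu\,(T-|t+T+1|)_+
$$
with a fixed non-negative mollifier supported in $[-1,1]$. We take $\nu=\nu(\eta)>0$ so small that $|\psi'|,|\psi''|\le\eta/2$. Then $\psi\ge0$, $\psi$ vanishes outside $[-2T-2,0]$ and $\psi(t)\ge\nu(T-1-|t+T+1|)$. The function $\kappa=e^{-\psi}$ therefore satisfies
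\begin{equation}\label{kappa}
0<\kappa\le1,\qquad|\kappa'|,|\kappa''|\le\eta\kappa,\qquad\int_{-2T-2}^0\kappa\,dt\le\frac{2e^{2\nu}}\nu.
\end{equation}
Define
$$
a(t)=\exp\left(\int_0^t\kappa\right),\qquad U(x)=U_\rho(x)=a(\ln|x|)\frac{P(x)}{|x|}.
$$
Then $U=P$ outside $B_1$. Near the origin $U$ is a constant multiple of $P$, so $U$ is smooth.

For $x=e^t\xi$ with $|\xi|=1$ we put $X=a(t)\xi$. We apply (\ref{Leibniz}) with $\Psi=P/|x|$, use that $a'=\kappa a$ and $a''=(\kappa^2+\kappa')a$, and compare with the case of constant $\kappa$. The result is
\begin{equation}\label{D2U}
D^2U(x)=G_{1-\kappa(t)}(X)+\kappa'(t)N(X),\qquad N(X)=\frac{P(X)}{|X|^4}X\otimes X.
\end{equation}
The map $N$ is Lipschitz and homogeneous of degree one. Since $|X|\le1$ for $x\in B_1$, the bound on $D^2U$ follows.

Let $y=e^{s}\zeta$ be a second point, with $s\le t$, and let $Y=a(s)\zeta$. By (\ref{kappa}),
$$
|\kappa(t)-\kappa(s)|+|\kappa'(t)-\kappa'(s)|\le2\eta\int_s^t\kappa=2\eta\ln\frac{|X|}{|Y|}\le2\eta\frac{|X-Y|}{|Y|}.
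$$
Moreover $\|\partial_\delta G_\delta(Y)\|+\|N(Y)\|\le C|Y|$ and $|\kappa'|\le\eta$. So (\ref{D2U}) gives
$$
\big\|D^2U(x)-D^2U(y)-\big(G_{1-\kappa(t)}(X)-G_{1-\kappa(t)}(Y)\big)\big\|\le C\eta|X-Y|,
$$
with $C$ independent of $\eta$ and $T$. By (\ref{mLip}) and (\ref{mG}) we can fix $\eta$ so that
\begin{equation}\label{mU}
m\big(\pm(D^2U(x)-D^2U(y))\big)\ge\frac{c_0}4|X-Y|.
\end{equation}

We next compare $|X-Y|$ with $|x-y|$. The map $x\mapsto X$ is a diffeomorphism of $\R^5$, linear near the origin and equal to the identity outside $B_1$. The smallest singular value of its derivative is $\kappa(t)a(t)e^{-t}$. For $t\le0$, since $|\psi'|\le1$ and $\psi(0)=0$,
$$
\ln\big(a(t)e^{-t}\big)=\int_t^0(1-e^{-\psi})\ge\left|\int_t^0(1-e^{-\psi})\psi'\right|\ge\psi(t)-1.
$$
Hence $\kappa ae^{-t}\ge1/e$, and the inverse map has Lipschitz constant at most $e$. Together with (\ref{mU}) this gives $\mm(U)\ge c_0/(4e)$.

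Finally, $U(r\xi)=a(\ln r)r^2P(\xi)$. Being a harmonic cubic, $P$ is orthogonal on the unit sphere to every polynomial of degree at most two. Therefore $E(U,r,0)\ge c\,a(\ln r)$. For $\rho\le r\le1$ the last estimate in (\ref{kappa}) gives $a(\ln r)\ge\exp(-2e^{2\nu}/\nu)$, which does not depend on $\rho$. \qed

\section{Proof of the Main Theorem for $n\ge5$.}\label{SecMain}

We work in $\R^5$ until the last paragraph of this section. Let $\mathcal A$ be the class of all $u\in C^\infty(\R^5)$ that equal $P$ outside a compact set and have $\mm(u)>0$. By (\ref{mG}) with $\delta=0$ we have $P\in\mathcal A$.

In \cite{Chu}, singular profiles are added to the background $P$ in disjoint balls. To reach every open set we must also place new profiles inside old ones, where the background is no longer $P$. We therefore first deform the cubic Taylor term
$$
Q_y(x)=\frac16D^3u(y)[x,x,x]
$$
into $P$, slowly as the scale decreases.

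\begin{lem}\label{plug}
Let $u\in\mathcal A$ and $y\in\R^5$. There is a constant $b=b(u,y)\in(0,1)$ such that for every $\rho\in(0,1)$ there is a function $V_\rho\in C^\infty(\R^5)$, vanishing outside $B_1$, with
$$
\mm(Q_y+V_\rho)\ge b,\qquad\|D^2V_\rho\|\le\frac1b,\qquad E(V_\rho,r,0)\ge b\quad\textrm{for }\rho\le r\le b.
$$
\end{lem}

{\sl Proof:} Constants in this proof may depend on $u$ and $y$, but not on $\rho$.

The map $v\mapsto D^2Q_z(v)$ is linear, and it is the limit of $(D^2u(z+\tau v)-D^2u(z))/\tau$ as $\tau\downarrow0$. Hence $\mm(Q_z)\ge\mm(u)$ for every $z$. Also $Q_z=P$ for large $|z|$. By moving $z$ from a distant point to $y$ we obtain a smooth family of homogeneous cubics $Q^t$, $t\in\R$, such that
$$
Q^t=P\ \textrm{ for }t\le-1,\qquad Q^t=Q_y\ \textrm{ for }t\ge0,\qquad\mm(Q^t)\ge\mm(u).
$$
For $0<\eps<1$ let $W(x)=Q^{\eps\ln|x|}(x)$. This function is smooth. It equals $Q_y$ outside $B_1$, and it equals $P$ in $B_{r_0}$, where $r_0=e^{-1/\eps}$.

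{\bf Claim:} {\sl If $\eps$ is small then $\mm(W)\ge\mm(u)/2$.}

{\sl Proof of the claim:} Let $x\ne x'$ with $|x'|\le|x|$. Keep $x$ fixed and put $Z=W-Q^{\eps\ln|x|}$. Then $Z(z)$ is a cubic form in $z$ with variable coefficients. These coefficients are bounded by $C\eps|\ln(|z|/|x|)|$, and their derivatives of order $i=1,2,3$ are bounded by $C\eps|z|^{-i}$. Thus
$$
|D^jZ(z)|\le C\eps|z|^{3-j}\left(1+\left|\ln\frac{|z|}{|x|}\right|\right),\qquad j=2,3.
$$
If $|x-x'|\le|x|/2$ we use the case $j=3$ on the segment from $x$ to $x'$. Otherwise we use the case $j=2$, which gives $\|D^2Z\|\le C\eps|x|$ on $\overline B_{|x|}$. In both cases
$$
\|D^2Z(x)-D^2Z(x')\|\le C\eps|x-x'|.
$$
By (\ref{mLip}) it follows that $m(\pm(D^2W(x)-D^2W(x')))\ge(\mm(u)-C\eps)|x-x'|$, and the claim follows.

Fix such an $\eps$. For $0<s\le r_0/2$ put
$$
W_\rho(x)=W(x)+s^3(U_\rho-P)(x/s).
$$
Then $W_\rho=W$ outside $B_s$, $W_\rho=s^3U_\rho(\cdot/s)$ in $B_{r_0}$, and $\|D^2W_\rho-D^2W\|\le Cs$ everywhere. Consider the quotient in the definition of $\mm(W_\rho)$. If both points lie in $B_{r_0}$ it is at least $\mm(U_\rho)\ge c$. If both lie outside $B_s$ it is at least $\mm(W)$. In the remaining case the points are at distance at least $r_0/2$, and the quotient is at least $\mm(W)-Cs/r_0$. We can therefore fix $s$, independently of $\rho$, so that $\mm(W_\rho)\ge c$.

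Let $V_\rho=W_\rho-Q_y$. It vanishes outside $B_1$ and $\|D^2V_\rho\|\le C$. By Proposition \ref{profile} and (\ref{E1}),
$$
E(V_\rho,r,0)\ge sE(U_\rho,r/s,0)-E(Q_y,r,0)\ge cs-Cr\quad\textrm{ for }\rho s\le r\le s.
$$
The three assertions now hold for all sufficiently small $b$. \qed

The next lemma is the inductive step. Notice that $\rho$ may be chosen after $R$.

\begin{lem}\label{step}
Let $u\in\mathcal A$ and $k\ge1$. There are $\eps,R_*\in(0,1)$ such that for all $R\in(0,R_*)$ and $\rho\in(0,1)$ there is a function $\tilde u\in\mathcal A$ with
\begin{equation}\label{close}
|\tilde u-u|,\ |\nabla\tilde u-\nabla u|,\ \|D^2\tilde u-D^2u\|\le R\quad\textrm{ in }\R^5
\end{equation}
and
\begin{equation}\label{Elarge}
E(\tilde u,r,z)\ge\eps R\quad\textrm{ for }z\in R\mathbb Z^5\cap B_k\textrm{ and }\rho R\le r\le\eps R.
\end{equation}
\end{lem}

{\sl Proof:} The third derivatives of $u-Q_y$ vanish at $y$. By compactness we can therefore cover $\overline B_k$ by finitely many balls $B_{d_i}(y_i)$, with $d_i<1$, such that $D^2(u-Q_{y_i})$ has Lipschitz constant at most $b_i/4$ in $B_{2d_i}(y_i)$. Here $b_i=b(u,y_i)$ is given by Lemma \ref{plug}, and we let $V_{i,\rho}$ be the corresponding functions. Put $b=\min b_i$, $R_*=\min d_i$ and
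$$
\beta=\min\left(\frac14,\,b,\,\frac{b\,\mm(u)}{16}\right).
$$

Let $R<R_*$ and $s=\beta R$. For each $z\in R\mathbb Z^5\cap B_k$ choose $i(z)$ with $z\in B_{d_{i(z)}}(y_{i(z)})$, and define
$$
\tilde u(x)=u(x)+\sum_zs^3V_{i(z),\rho}\left(\frac{x-z}s\right).
$$
The finitely many summands are supported in the disjoint balls $\overline B_s(z)$, and their Hessians are bounded by $s/b\le R$. Integrating from the boundaries of these balls we obtain (\ref{close}).

We check that $\mm(\tilde u)>0$. If $|x-x'|\ge R/2$, then by (\ref{mLip})
$$
m\big(D^2\tilde u(x)-D^2\tilde u(x')\big)\ge\mm(u)|x-x'|-\frac{4s}b\ge\frac{\mm(u)}2|x-x'|.
$$
If neither point lies in any of the balls $B_s(z)$, then the two Hessians are those of $u$. In the remaining case both points lie in one ball $B_{3R/4}(z)$. This ball meets no other $B_s(z')$, and it is contained in $B_{2d_i}(y_i)$ for $i=i(z)$. In it we can write
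$$
\tilde u(x)=s^3(Q_{y_i}+V_{i,\rho})\left(\frac{x-z}s\right)+\big(u(x)-Q_{y_i}(x-z)\big).
$$
The first term has margin at least $b_i$. The Hessian of the second term differs from $D^2(u-Q_{y_i})$ by a constant, so its Lipschitz constant is at most $b_i/4$. By (\ref{mLip}),
$$
m\big(D^2\tilde u(x)-D^2\tilde u(x')\big)\ge\frac{b_i}2|x-x'|.
$$
Hence $\tilde u\in\mathcal A$.

Since $D^3u$ is bounded, (\ref{E1}) gives $E(u,r,z)\le C_ur$ for some constant $C_u$. By Lemma \ref{plug},
$$
E(\tilde u,r,z)\ge sb-C_ur\quad\textrm{ for }\rho s\le r\le bs.
$$
This implies (\ref{Elarge}) with $\eps=\beta b/(2+2C_u)$. \qed

We now construct the solution. Let $u_0=P$. Given $u_{k-1}\in\mathcal A$, let $\eps_k$ and $R_{*,k}$ be the constants that Lemma \ref{step} provides for $u_{k-1}$ and $k$. First choose $R_k<\min(R_{*,k},1/2)$ so small that
\begin{equation}\label{Rk}
R_k^{1/k}\le\eps_k\quad\textrm{ and, if }k\ge2,\quad R_k\le\frac12\eps_{k-1}R_{k-1}.
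\end{equation}
Then choose $r_k>0$ so small that
\begin{equation}\label{rk}
r_k\le R_k^{k+1}\quad\textrm{ and }\quad k\,\omega(2r_k)\le R_k^{1+1/k}.
\end{equation}
Let $u_k\in\mathcal A$ be the function given by the lemma for $R=R_k$ and $\rho=r_k/R_k$. We write $\mathcal Z_k=R_k\mathbb Z^5\cap B_k$.

By (\ref{close}) and (\ref{Rk}), the functions $u_k$ and their first and second derivatives converge uniformly. The limit $u$ belongs to $C^2(\R^5)$ and
\begin{equation}\label{tail}
\|D^2u-D^2u_k\|\le\sum_{j>k}R_j\le2R_{k+1}\le\eps_kR_k.
\end{equation}
Every $u_k$ satisfies (\ref{pair}) with the constant $\theta$ of Definition \ref{margin}, and hence so does $u$. By Lemma \ref{operator}, $u$ is a classical solution of (\ref{Eq}) with $\Lambda=1+5/\theta$. This constant does not depend on $\omega$.

From (\ref{Elarge}), (\ref{tail}) and (\ref{E1}) we get $E(u,r,z)\ge\eps_kR_k/2$ for $z\in\mathcal Z_k$ and $r_k\le r\le\eps_kR_k$. By (\ref{E2}) and (\ref{Rk}) it follows that
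\begin{equation}\label{key}
E(u,2r,x)\ge\frac18R_k^{1+1/k}\quad\textrm{ if }\operatorname{dist}(x,\mathcal Z_k)\le r\textrm{ and }r_k\le r\le R_k^{1+1/k}.
\end{equation}
Notice also that every $x\in\R^5$ satisfies $\operatorname{dist}(x,\mathcal Z_k)\le2R_k$ for all large $k$.

By Baire's theorem the set
$$
\bigcap_{l\ge1}\,\bigcup_{k\ge l}\,\bigcup_{z\in\mathcal Z_k}B_{r_k}(z)
$$
is a dense $G_\delta$ set. If $x$ belongs to it, then (\ref{key}) and (\ref{rk}) give $E(u,2r_k,x)\ge k\,\omega(2r_k)/8$ for infinitely many $k$. So $x\in S_\omega(u)$ by (\ref{E3}).

To prove (\ref{Dim}) we use points that are well approximated by the lattices, as is common in multifractal analysis (see for instance \cite{Ja}). Let $0<\gamma<\alpha<1$, and let $A_\gamma$ be the set of all $x$ such that $\operatorname{dist}(x,\mathcal Z_k)\le R_k^{1/\gamma}$ for infinitely many $k$. For large $k$ the radius $r=R_k^{1/\gamma}$ is allowed in (\ref{key}). Hence for $x\in A_\gamma$ we have, along a subsequence,
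$$
\frac{E(u,2r,x)}{r^\alpha}\ge\frac18R_k^{1+1/k-\alpha/\gamma}\to\infty.
$$
Thus $A_\gamma\subset S_\alpha(u)$. If $0<s<5\gamma$ then $(R_k^{1/\gamma})^{s/5}>2R_k$ for large $k$. So the balls of radius $R_k^{1/\gamma}$ with centres in $\mathcal Z_k$, $k\ge1$, satisfy the assumption of Theorem \ref{MTP}. We conclude that $\dim_{\mathcal H}(A_\gamma\cap B)\ge s$ for every ball $B$. Letting $s\uparrow5\gamma$ and $\gamma\uparrow\alpha$ gives
$$
\dim_{\mathcal H}\big(S_\alpha(u)\cap B\big)\ge5\alpha,
$$
which is (\ref{Dim}) for $n=5$.

For $n>5$ let $\bar u(x,x')=u(x)$, where $x'\in\R^{n-5}$. Then $\bar u$ satisfies (\ref{pair}) with the same $\theta$, so Lemma \ref{operator} applies with $\Lambda=1+n/\theta$. We have $S_\omega(\bar u)\supset S_\omega(u)\times\R^{n-5}$, and the same holds for $S_\alpha$. Taking the product with a ball in $\R^{n-5}$ raises the Hausdorff dimension by $n-5$. This completes the proof of Theorem \ref{Main} for $n\ge5$. \qed

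\section{Proof of the Main Theorem for $n=4$.}

Here the leading polynomial is quadratic. We write the solution as a harmonic quadratic polynomial whose coefficient drifts with the scale, plus a corrector whose size is the speed of the drift. Such decompositions are used for the unstable obstacle problem in \cite{ASW}. With $q$ and $\Phi$ from Theorem \ref{KimThm}, the function is
$$
u(x)=\tau(\ln|x|)\,q(x)+\tau'(\ln|x|)\,\Phi(x),\qquad u(0)=0.
$$
The choices $\tau(t)=t$ and $\tau(t)=-e^{-\delta t}$ give the solutions with unbounded Hessian in \cite[Theorem 1.1 and Remark 4.3]{Kim}. We need a coefficient that converges as $t\to-\infty$, but arbitrarily slowly.

Let $\eta\in(0,1)$ be a small absolute constant. Choose $r_k\downarrow0$ with $r_k<1$ and $\omega(r_k)\le4^{-k}$, and put
$$
\tau(t)=\sum_{k=1}^\infty2^{-k}e^{\eps_kt},\qquad\eps_k=\min\left(\eta,\frac1{|\ln r_k|}\right).
$$
Then $\tau$ is smooth, $\tau(t)\to0$ as $t\to-\infty$, and
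\begin{equation}\label{tau}
0<\tau^{(j+1)}\le\eta\,\tau^{(j)}\quad\textrm{ for all }j\ge0.
\end{equation}
By (\ref{Leibniz}) we have, for $x=e^t\xi$,
\begin{equation}\label{D2u4}
D^2u(x)=\tau(t)D^2q+\tau'(t)H(\xi)+\tau''(t)H_2(\xi)+\tau'''(t)H_3(\xi),
\end{equation}
where $H_2$ and $H_3$ do not depend on $\tau$. The maps $H$, $H_2$ and $H_3$ are smooth and even on the unit sphere. They are therefore Lipschitz with respect to $\varrho(\xi,\zeta)=\min(|\xi-\zeta|,|\xi+\zeta|)$. By (\ref{tau}), $u$, $\nabla u$ and $D^2u$ tend to zero at the origin, so $u\in C^2(\R^4)$ and $T_0u=0$.

Let $y=e^s\zeta$ be a second point, and put
$$
\mu=\tau(t)-\tau(s),\qquad\ell=\tau'(t)\varrho(\xi,\zeta),\qquad M=\mu D^2q+\tau'(t)\big(H(\xi)-H(\zeta)\big).
$$
By (\ref{tau}) we have $|\tau^{(j)}(t)-\tau^{(j)}(s)|\le\eta|\mu|$ for $j=1,2,3$, and $\tau'',\tau'''\le\eta\tau'$. So (\ref{D2u4}) gives
$$
\|D^2u(x)-D^2u(y)-M\|\le C\eta(|\mu|+\ell),\qquad\|M\|\le C(|\mu|+\ell).
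$$
We bound $\lambda_1(M)$ from below in two ways, as in \cite[Lemma 5.1]{Kim}. Testing with vectors in $\{q=0\}$ and using Theorem \ref{KimThm} gives $\lambda_1(M)\ge c\ell$. Since $D^2q$ has the eigenvalues $\pm2$, we also have $\lambda_1(M)\ge2|\mu|-C\ell$. A suitable convex combination of the two inequalities is $\lambda_1(M)\ge c(|\mu|+\ell)$.

If $\eta$ is small enough, it follows that (\ref{pair}) holds for $x,y\ne0$ with an absolute constant in place of $\theta$. By continuity it holds for all $x$ and $y$. Lemma \ref{operator} now shows that $u$ solves (\ref{Eq}), with $\Lambda$ independent of $\omega$.

Finally take $\xi=(1,0,0,1)/\sqrt2$, so that $q(\xi)=1$. We may assume that $\eta|\Phi(\xi)|\le1/2$. Then
$$
\frac{u(r_k\xi)}{r_k^2}\ge\frac12\tau(\ln r_k)\ge\frac{2^{-k}}{2e}\ge\frac{2^k}{2e}\,\omega(r_k).
$$
Hence $0\in S_\omega(u)$, and the proof of Theorem \ref{Main} is complete. \qed

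\end{document}
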